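# Ranks of operators with and without strict comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown and Toms computed the Cuntz semigroup of a simple, unital, exact C\*-algebra with strict comparison, assuming that all bounded ranks occur. We remove exactness, simplicity, unitality and the assumption on ranks: a C\*-algebra with strict comparison is pure as soon as it has no elementary ideal-quotients. We also show that ranks cannot be realized in general. There is a simple unital AH algebra with more than one trace in which every finite continuous rank function is constant. This answers the rank problem negatively.

## 1. Introduction

Write $\mathrm{Cu}(A)=W(A\otimes\mathcal K)$. A C\*-algebra $A$ has *strict comparison* if $\mathrm{Cu}(A)$ is almost unperforated, that is, if $(k+1)x\le ky$ implies $x\le y$. It is *almost divisible* if for all $x'\ll x$ and $k\ge1$ there is $z$ with $kz\le x$ and $x'\le(k+1)z$. It is *pure* if it has both properties. It is *nowhere scattered* if no quotient has a nonzero elementary ideal [TV1]. A simple algebra is nowhere scattered exactly when it is non-elementary.

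The main theorem of Brown and Toms [BT, Theorem 2.5] states that
$$\mathrm{Cu}(A)\cong V(A)\sqcup \mathrm{SAff}(T(A))$$
if $A$ is simple, unital, exact and tracial, has strict comparison, and every bounded, strictly positive, lower semicontinuous affine function on $T(A)$ is the rank $\tau\mapsto d_\tau(a)$ of a matrix over $A$ not equivalent to a projection. Here $\mathrm{SAff}$ denotes the suprema of increasing sequences of strictly positive continuous affine functions.

### The best previous results

- Elliott, Robert and Santiago [ERS] extended the computation to non-simple algebras, assuming pureness.
- All ranks occur in separable nowhere scattered algebras of stable rank one. This is due to Thiel [T1] in the simple unital case, and to Antoine, Perera, Robert and Thiel [APRT2] in general.
- Thiel [T2, Theorem 4.4] recently proved that strict comparison implies pureness under two further hypotheses: all 2-quasitraces are traces, and $A$ has the Global Glimm Property. This removes the rank hypothesis from [BT], but not exactness.
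- Thiel [T2, Theorem 2.3] also proved that in every simple unital non-elementary algebra, every strictly positive continuous affine function on $T(A)$ is a *uniform limit* of ranks.

Two questions remained. The first is whether strict comparison implies pureness for nowhere scattered algebras. This was asked even for nuclear algebras, as part of the non-simple Toms–Winter question [APTV, §1.3]. The second is whether all ranks occur *exactly* in every simple, non-elementary, stably finite algebra. It is attributed to N. Brown and recorded as open in [EHSSTW]; see also [STW, Problem XXIII]. We answer both.

### New results

**Theorem A.** *A C\*-algebra is pure if and only if it is nowhere scattered and has strict comparison.*

There is no assumption on quasitraces, so this is new even for simple unital algebras. The Global Glimm Property, which follows from pureness, becomes a conclusion. Thus the theorem is also new for nuclear algebras.

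Let $F$ be the cone of functionals on $\mathrm{Cu}(A)$, and put $\hat x(\lambda)=\lambda(x)$. Let $L(F)$ be the smallest semigroup of functions on $F$ that contains all $\hat x/n$ and is closed under suprema of increasing sequences.

**Corollary B.** *Let $A$ be nowhere scattered with strict comparison.*

1. *The map $x\mapsto\hat x$ is an isomorphism from the ordered semigroup of purely non-compact elements of $\mathrm{Cu}(A)$, in the sense of [ERS], onto $L(F)$.*
2. *If $A$ is simple and unital, and its space $QT_1(A)$ of normalized 2-quasitraces is nonempty, then*
$$\mathrm{Cu}(A)\cong V(A)\sqcup\mathrm{SAff}(QT_1(A)),$$
*with addition and order as in [BT].*

Without strict comparison, the surjectivity in Corollary B fails.

**Theorem C.** *There is a separable, simple, unital AH algebra $A$ with more than one tracial state and the following property. If $a\in(A\otimes\mathcal K)_+$ and $\tau\mapsto d_\tau(a)$ is finite and continuous on $T(A)$, then this function is constant.*

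So no nonconstant continuous affine function on $T(A)$ is a rank, and Thiel's approximation theorem cannot be made exact.

**Remark.** Two recent preprints announce the following for separable nuclear algebras. Almost unperforation and "full" almost divisibility imply $\mathcal Z$-stability [O1]. For nowhere scattered algebras, $\mathcal Z$-stability is equivalent to finite nuclear dimension [O2]. We understand full almost divisibility as solvability of $kz\le x\le(k+1)z$, which holds in pure algebras [APT, Proposition 7.3.7]. Granting these results, Theorem A supplies the last implication of the non-simple Toms–Winter question. Nothing below depends on them.

**Sources of ideas.** The use of interpolation to realize ranks comes from [T1, APRT2], where it rests on stable rank one. Our new ingredient for Theorem A is a weak interpolation property that follows from comparison alone. The treatment of a single functional through an AW\*-algebra follows [BH, APRT1, APTV]. The algebra in Theorem C is modelled on Villadsen's twisted inductive limits [V]. The new ingredient there is a splitting lemma for operator fields of varying rank, whose cohomological cost does not depend on the size of the ambient matrices.

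## 2. Standard facts

Write $\mathrm{Her}(a)=\overline{aAa}$. For any element or matrix $r$, put $[r]=[r^*r]$. Then $[srt]\le[r]$ and $[r+r']\le[r]+[r']$. Order zero maps are completely positive and contractive. We use the following results.

**(P1)** [Rø, §2]. If $a,b\ge0$ and $\|a-b\|<\delta$, then $(a-\delta)_+\precsim b$. If $h\precsim b$ and $f\ge0$ is continuous and vanishes near $0$, then $f(h)=u^*u$ for some $u$ with $uu^*\in\mathrm{Her}(b)$. Moreover $[f(h)]\ll[h]$.

**(P2)** [Lo]. Order zero maps from $M_k$ lift along quotient maps. An order zero map $\varphi:M_k\to\mathrm{Her}(a)$ satisfies $k[\varphi(e_{11})]\le[a]$.

**(P3)** [ERS, §4]. The functionals are the maps $d_\tau$ given by lower semicontinuous 2-quasitraces. The space $F$ is compact Hausdorff, and $\lambda_\alpha\to\lambda$ if and only if
$$\limsup\lambda_\alpha(x')\le\lambda(x)\le\liminf\lambda_\alpha(x)\quad\text{whenever }x'\ll x.$$

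**(P4)** [ERS, Proposition 6.2]. Under strict comparison, $\hat x\le\gamma\hat y$ with $0<\gamma<1$ implies $x\le y$.

**(P5)** [TV2, Lemma 2.2]. If $v'\ll v$ and $kv\le x$, then there is $d$ with $(k-1)v'+d\le x\le kd$.

**(P6)** [APTV, Theorem C and Proposition 5.2]. Suppose that $A$ has strict comparison. Suppose also that there is a constant $C\in\mathbb N$ such that, for all $x'\ll x$ and $l\ge1$, some $z$ satisfies $lz\le x$ and $x'\le C(l+1)z$. Then $A$ is pure. Pure algebras have the Global Glimm Property and are therefore nowhere scattered.

**(P7)** [BH, §§I.4, II.2], [H, §4]. A 2-quasitrace $\tau$ of norm one on $B$ extends to a normalized 2-quasitrace on the minimal unitization $\tilde B$. For a free ultrafilter $\omega$, the quotient
$$\ell^\infty(\tilde B)\big/\{(b_n):\lim\nolimits_\omega\tau(b_n^*b_n)=0\}$$
is a finite AW\*-algebra, on which $\lim_\omega\tau$ is a faithful quasitrace. A finite AW\*-algebra without type I summand contains each $M_k$ unitally [Be].

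## 3. Interpolation from comparison

The next lemma is Riesz interpolation up to a factor $3$ and an error of arbitrarily small rank. The error term takes care of infinite quotients.

**Lemma 3.1.** *Let $A$ have strict comparison. Suppose that $v_i'\ll v_i\le x$ and $3v_i\le y$ in $\mathrm{Cu}(A)$ for $i=1,\dots,n$. For every $\varepsilon>0$ there are $z,s\in\mathrm{Cu}(A)$ with*
$$z\le x,\qquad z\le y,\qquad \hat s\le\varepsilon\hat y,\qquad v_i'\le z+s\quad(i=1,\dots,n).$$

*Proof.* We may assume that $A$ is stable. Write $x=[a]$ and $y=[b]$, and put $X=\overline{bAa}$. Every $r\in X$ satisfies $[r]\le x$ and $[r]\le y$. Fix an integer $K\ge n/\varepsilon$, and let
$$G_i=\{r\in X:\ v_i'\ll[r]+s_i\text{ for some }s_i\text{ with }Ks_i\le y\}.$$
If $v_i'\ll[r]+s_i$, then $v_i'\ll[(r^*r-\delta)_+]+s_i$ for some $\delta>0$. So $G_i$ is open by (P1).

It suffices to show that each $G_i$ is dense. We can then pick $r\in\bigcap_iG_i$ and set $z=[r]$ and $s=\sum_i s_i$. Fix $i$, $r\in X$ and $\eta>0$. We find $r'\in G_i$ with $\|r'-r\|\le4\eta$.

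*Step 1: coordinates.* By (P1) there are $h\in\mathrm{Her}(a)_+$ and $\delta>0$ with $[h]\le v_i$ and $v_i'\ll[(h-3\delta)_+]$. Put
$$e=(h-\delta)_+,\qquad g=\min\big(\delta^{-1}(e-\delta)_+,1\big),\qquad E=e\otimes1_3.$$
Then $[g]\ll[e]$. Since $g$ acts as a unit on $(h-3\delta)_+$,
$$v_i'\ll[(g^4-\tfrac34)_+].\tag{3.1}$$
Apply (P1) to $h\otimes1_3\precsim b$, with a $[0,1]$-valued function equal to $1$ on $[\delta,\infty)$. This gives a row $u=(u_1,u_2,u_3)$ with entries in $X$ such that $\|u\|\le1$ and $u^*uE=E$.

Consider the column $t=u^*rg\in A^3$ and the element
$$c=(\eta^2E^2-Ett^*E)_+\in\mathrm{Her}(E)\subseteq M_3(A).$$
From $\eta^2E^2\le c+Ett^*E$ and $[t]\le[g]$ we get
$$3[e]\le[c]+[g].\tag{3.2}$$

*Step 2: the error term.* Let $I$ be the ideal of $A$ generated by the entries of $c$. Bars denote images in $A/I$. By (3.2), $3[\bar e]\le[\bar g]\le[\bar e]$, and hence $K[\bar e]\le[\bar e]$.

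By (P1) there is a row $\rho$ of length $K$ over $A/I$ with $\rho^*\rho=\bar g\otimes1_K$ and $\rho\rho^*\in\mathrm{Her}(\bar e)$. The assignment $e_{jl}\mapsto\rho_j\rho_l^*$ defines an order zero map. Lift it to an order zero map $\varphi:M_K\to\mathrm{Her}(e)$, and put
$$s_i=[\varphi(e_{11})],\qquad d=[c]+s_i.$$
Then $Ks_i\le[e]\le y$.

The image of $s_i$ in $\mathrm{Cu}(A/I)$ is $[\bar g]=[\bar e]$. Thus $e$ lies in the ideal generated by $I$ and $\varphi(e_{11})$. As $[g]\ll[e]$, we have $[g]\le md$ for some $m$.

By (3.2), $2[e]+[g]\le d+[g]$. Iterating this $m+1$ times gives
$$(2m+2)[e]\le(m+1)d+[g]\le(2m+1)d.$$
Almost unperforation yields $[e]\le d=[c]+s_i$.

*Step 3: the perturbation.* Since $c\in\mathrm{Her}(E)$, we have $[EcE]=[c]$. Apply (P1) to $e\precsim EcE\oplus\varphi(e_{11})$. We obtain a column $w\in A^3$ and $q\in A_+$ with
$$g=w^*w+q,\qquad ww^*\in\mathrm{Her}(EcE),\qquad[q]\le s_i.$$
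In particular $\|w\|\le1$, the entries of $w$ lie in $\mathrm{Her}(e)$, and $u^*uw=w$.

For every column $\xi\in A^3$,
$$(Ec\xi)^*(\eta^2-tt^*)(Ec\xi)=\xi^*c^3\xi\ge0.$$
The column $w$ is a limit of columns of the form $Ec\xi$. Hence $w^*tt^*w\le\eta^2w^*w$, and so $\|w^*t\|\le\eta$.

Put $r'=r+4\eta\,uw\in X$ and
$$T=\frac1{4\eta}w^*u^*r'g+qg=g^2+\frac1{4\eta}w^*t.$$
The first expression gives $[T]\le[r']+s_i$. The second gives $\|T-g^2\|\le\frac14$, so $\|T^*T-g^4\|\le\frac9{16}<\frac34$. By (P1) and (3.1), $v_i'\ll[r']+s_i$. Thus $r'\in G_i$. ∎

## 4. Proofs of Theorem A and Corollary B

We first divide with respect to one functional. This needs no comparison.

**Lemma 4.1.** *Let $A$ be nowhere scattered. For $x\in\mathrm{Cu}(A)$, $\lambda\in F$ and $k\ge1$,*
$$\lambda(x)=\sup\{k\lambda(v):kv\le x\}.$$

*Proof.* Only "$\le$" needs proof, and we may assume $\lambda(x)>0$. Write $x=[a]$ for a positive contraction $a\in A\otimes\mathcal K$, and let $B=\mathrm{Her}(a)$. Since $A$ is nowhere scattered, $B$ has no nonzero finite-dimensional representation.

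Suppose first that $\lambda(x)<\infty$, and normalize so that $\lambda(x)=1$. Then $\lambda$ gives a 2-quasitrace $\tau$ of norm one on $B$, with $\tau(a^{1/n})\to1$. Let $M$ be the AW\*-algebra of (P7). The sequence $(a^{1/n})_n$ represents its unit, so $\ell^\infty(B)\to M$ is onto.

Let $p\in M$ be a central projection such that $pM$ is of type $\mathrm I_m$. Finite-dimensional representations separate the points of $pM$, so $p$ annihilates the image of the constant sequences from $B$. Hence $p\le1-a^{1/n}$ for each $n$, and $p=0$ by faithfulness.

Therefore $M$ contains $M_k$ unitally. Lift this embedding to a sequence of order zero maps $\varphi_n:M_k\to B$. The classes $v_n=[\varphi_n(e_{11})]$ satisfy $kv_n\le x$ and
$$\lim\nolimits_\omega\lambda(v_n)\ge\lim\nolimits_\omega\tau(\varphi_n(e_{11}))=1/k.$$

Now suppose that $\lambda(x)=\infty$. If $\lambda(x')<\infty$ for all $x'\ll x$, apply the finite case to these elements. Otherwise fix $x'\ll x$ with $\lambda(x')=\infty$. By Glimm's lemma [RR, Proposition 3.10], every nonzero quotient of $B$ receives a nonzero order zero map from $M_k$. By (P2), the ranges of the order zero maps $M_k\to B$ therefore generate $B$ as an ideal. Hence $x'\le v_1+\dots+v_m$ for some $v_j$ with $kv_j\le x$. One of the values $\lambda(v_j)$ is infinite. ∎

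**Proof of Theorem A.** Necessity is part of (P6). Assume that $A$ is nowhere scattered with strict comparison. Let $x'\ll x$ and $l\ge1$. By (P6), it suffices to find $z$ with
$$lz\le x,\qquad x'\le21\,l\,z.\tag{4.1}$$
Put $k=10l$ and choose $x''$ with $x'\ll x''\ll x$.

*Lower bounds.* Let $P$ be the closure of $\{\lambda\in F:\lambda(x')\ge1\}$. By (P3), $P$ is compact and $\lambda(x'')\ge1$ on $P$. For each $\lambda\in P$, Lemma 4.1 gives $v'\ll v$ with $kv\le x''$ and $\lambda(v')>1/(2k)$. The last condition is open in $\lambda$. By compactness and homogeneity, there are $v_i'\ll v_i$, for $i=1,\dots,n$, such that
$$kv_i\le x'',\qquad\widehat{x'}\le2k\max_i\widehat{v_i'}\quad\text{on }F.\tag{4.2}$$
This includes the functionals with $\lambda(x')=\infty$, since all their positive multiples lie in $P$.

*Upper bounds.* The set $Q=\{\lambda:\lambda(x)\le1\}$ is compact. Let $\lambda\in Q$. By Lemma 4.1, choose $v'\ll v$ with $kv\le x$ and $\lambda(x)-(k-1)\lambda(v')<2/k$. By (P5) there is $d\le x$ with $x\le kd$ and $\lambda(d)<2/k$. Choose $y\ll d$ with $x''\le ky$. By (P3), $\mu(y)<2/k$ for all $\mu$ near $\lambda$. By compactness and homogeneity, there are $y_1,\dots,y_m\le x$ such that
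$$x''\le ky_j,\qquad\min_j\hat y_j\le\frac2k\hat x\quad\text{on }F.\tag{4.3}$$
The inequality is automatic where $\hat x$ is $0$ or $\infty$.

*Interpolation.* We have $kv_i\le ky_j$, so $3v_i\le4y_j$ for all $i,j$ by (P4). Choose chains
$$v_i'=v_i^{(m)}\ll\dots\ll v_i^{(1)}\ll v_i^{(0)}=v_i,$$
and put $z_0=x$.

Suppose that $z_{j-1}$ dominates every $v_i^{(j-1)}$. Apply Lemma 3.1 to $v_i^{(j)}\ll v_i^{(j-1)}$, with upper bounds $z_{j-1}$ and $4y_j$, and with $\varepsilon=1/(4mk)$. Let $z_j$ be the sum of the two resulting elements. Then
$$v_i^{(j)}\le z_j\ \text{ for all }i,\qquad\hat z_j\le\min(\hat z_{j-1},4\hat y_j)+\frac1{mk}\hat x.$$

Put $z=z_m$. By (4.3) and (4.2),
$$\hat z\le4\min_j\hat y_j+\frac1k\hat x\le\frac9k\hat x,\qquad\widehat{x'}\le2k\hat z.$$
That is, $l\hat z\le\frac9{10}\hat x$ and $\widehat{x'}\le20\,l\hat z$. Now (P4) gives (4.1). ∎

**Proof of Corollary B.** By Theorem A and [APT, Proposition 7.3.7], for all $x$ and $k$ there is $z$ with $kz\le x\le(k+1)z$. For almost unperforated Cuntz semigroups with this property, (1) is [ERS, Theorem 6.6]. Our description of $L(F)$ agrees with theirs by [Rob, §3].

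In (2), $A$ is stably finite. The purely non-compact elements are then all classes except those of nonzero projections [ERS, Proposition 6.4]. Every nonzero rank function lies in $\mathrm{SAff}(QT_1(A))$. Conversely, a strictly positive continuous affine function on $QT_1(A)$ extends to a continuous linear function $F\to[0,\infty]$, and such functions belong to $L(F)$ by its definition in [ERS]. So $L(F)\setminus\{0\}=\mathrm{SAff}(QT_1(A))$, and (1) gives the required bijection.

It remains to compare a projection class $p$ with a non-projection class $y$. If $p\le y$, then $y=p+y_0$ with $y_0\ne0$, so $\hat p<\hat y$ on $QT_1(A)$. The converse follows from compactness and (P4).

For each $y'\ll y$, functional calculus gives $y_1\ne0$ with $y'+y_1\le y$. Together with (P4), this shows that $\hat y\le\hat p$ implies $y\le p$. It also shows that $p+y$ is not a projection class, since otherwise $p+y=p+y'$ for some $y'\ll y$. These are the rules of [BT]. ∎

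## 5. A splitting lemma

We turn to Theorem C. Bundles are complex Hermitian vector bundles of constant finite rank. We write $H^*$ for Čech cohomology with rational coefficients, $H_c^*$ for its compactly supported version, and $\mathrm e(V)$ for the Euler class. See [Br] for the general cohomological facts used. We omit pullbacks from the notation when they are clear.

**Lemma 5.1.** *Let $Z$ be compact metrizable. Let $H,V_1,\dots,V_k$ be nonzero bundles over $Z$, with $k\ge2$, and let $\sigma_j:V_j\to H$ be bundle maps. Let $x$ be a positive section of $\mathrm{End}(H)$ of rank at most $R\in\mathbb N$ at every point. Put*
$$\Delta=\prod_{i<j}\mathrm e(V_i^*\otimes V_j).$$
*Then there are a compact metrizable space $Z'$, a map $q:Z'\to Z$, and pairwise orthogonal positive sections $x_1,\dots,x_k$ of $\mathrm{End}(q^*H)$ such that*
$$\sum_jx_j=q^*x,\qquad x_j\sigma_i=0\quad(i\ne j),$$
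*and $\Delta^R$ annihilates the kernel of $q^*:H^*(Z)\to H^*(Z')$.*

*Proof.* *The case $R=1$.* Let $Z'$ be the space of all tuples $(z,x_1,\dots,x_k)$ in which the $x_j$ are pairwise orthogonal positive operators on $H_z$ satisfying the displayed equations at $z$. This space is compact.

Let $C=\{z:x(z)=0\}$ and $U=Z\setminus C$. Over $C$, the map $q$ is a homeomorphism. Over $U$, exactly one $x_j$ is nonzero. So $q^{-1}(U)$ is the topological disjoint union of the relatively closed sets
$$U_j=\{z\in U:x(z)\sigma_i(z)=0\text{ for all }i\ne j\}.$$
We obtain a commutative diagram with exact rows:
$$\begin{array}{ccccccc}
H^{*-1}(C)&\xrightarrow{\partial}&H_c^*(U)&\to&H^*(Z)&\to&H^*(C)\\
\|&&\downarrow&&\downarrow&&\|\\
H^{*-1}(C)&\to&\bigoplus_jH_c^*(U_j)&\to&H^*(Z')&\to&H^*(C).
\end{array}$$
Suppose that $q^*\alpha=0$. Then $\alpha$ is the image of some $\beta\in H_c^*(U)$. After subtracting an element of the image of $\partial$, we may assume that $\beta$ restricts to zero on every $U_j$. Hence, for every $j$, the class $\beta$ comes from $H_c^*(U\setminus U_j)$.

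The range of $x$ is a line bundle $\ell$ over $U$. Put $\chi_i=\mathrm e(V_i^*\otimes\ell)\in H^*(U)$. The section $(x\sigma_i)_{i\ne j}$ of $\bigoplus_{i\ne j}V_i^*\otimes\ell$ vanishes nowhere on $U\setminus U_j$. So its Euler class is zero there, and
$$\Big(\prod_{i\ne j}\chi_i\Big)\beta=0\qquad(j=1,\dots,k).\tag{5.1}$$

The class $\chi_i$ is the value at $c_1(\ell)$ of the monic polynomial whose roots are the Chern roots of $V_i$. The resultant of the $i$th and $j$th polynomials is $\pm\mathrm e(V_i^*\otimes V_j)$. A resultant lies in the ideal generated by the two polynomials. Therefore $\Delta|_U$ lies in the product of the ideals $(\chi_i,\chi_j)$, $i<j$, of $H^{\mathrm{even}}(U)$.

This product is generated by monomials that choose one factor from each pair. Such a monomial omits at most one index, so it annihilates $\beta$ by (5.1). Thus $\Delta\beta=0$, and hence $\Delta\alpha=0$.

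*The general case.* Let $Z_0$ be the compact space of tuples $(z,y_1,\dots,y_R)$, where the $y_i$ are pairwise orthogonal positive operators on $H_z$ of rank at most one, with sum $x(z)$. The symmetric group $S_R$ acts on $Z_0$.

The fibre of $Z_0/S_R\to Z$ over $z$ is a product of spaces $U(m)/N(T^m)$, one for each nonzero eigenvalue of $x(z)$. Here $m$ is the multiplicity of the eigenvalue and $N(T^m)$ is the normalizer of the maximal torus. These spaces are rationally acyclic, because $H^*(U(m)/T^m)$ is the regular representation of $S_m$. The Vietoris–Begle theorem and the transfer for finite group actions give
$$H^*(Z)\cong H^*(Z_0/S_R)\cong H^*(Z_0)^{S_R}.$$
So $H^*(Z)\to H^*(Z_0)$ is injective.

Apply the rank one case successively to $y_1,\dots,y_R$. This gives maps $Z'=Z_R\to\dots\to Z_0$ and decompositions $y_i=\sum_jy_{ij}$ over $Z'$. Put $x_j=\sum_iy_{ij}$. At each of the $R$ steps the kernel in cohomology is annihilated by $\Delta$. So the kernel of the composite is annihilated by $\Delta^R$. ∎

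## 6. An obstruction that survives twisted products

Fix $\theta,\Lambda>0$. For a positive operator $x$ on a finite-dimensional space, put
$$\Phi(x)=\operatorname{rank}x+\Lambda\dim\ker(x-\theta).$$
This is additive on orthogonal sums.

A *datum* $(X,V,\kappa,G)$ consists of a closed connected oriented manifold $X$ of positive dimension, a nonzero bundle $V$ over $X$, a self-adjoint section $\kappa$ of $\mathrm{End}(V)$, and a continuous function $G:X\to\mathbb R$. Let $\omega_X$ generate the top cohomology of $X$.

Call the datum *obstructed* if the following holds. Let $Z$ be compact metrizable and $p:Z\to X$ continuous. Let $H$ be a bundle over $Z$, let $x$ be a positive section of $\mathrm{End}(H)$, and let $\sigma:p^*V\to H$ be a bundle map. If
$$\sigma^*(x-\theta)\sigma>p^*\kappa\quad\text{and}\quad\Phi(x)<G\circ p\tag{6.1}$$
at every point of $Z$, then $p^*\omega_X=0$. The first inequality means that the difference is positive definite.

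**Lemma 6.1.** *Suppose that $G\le\Lambda$, that $\kappa(\xi)>0$ for some $\xi\in X$, and that $G(\xi')\le\operatorname{rank}V$ for some $\xi'\in X$. Then the datum is obstructed.*

*Proof.* Assume (6.1). Since $\Phi(x)<\Lambda$, the number $\theta$ is never an eigenvalue of $x$. So the number of eigenvalues above $\theta$, counted with multiplicity, is locally constant on $Z$. It is at least $\operatorname{rank}V$ over $\xi$, and less than $\operatorname{rank}V$ over $\xi'$.

Thus $Z$ is the disjoint union of two clopen sets, neither of which maps onto $X$. The class $\omega_X$ vanishes on the complement of any point. Hence $p^*\omega_X=0$. ∎

Given a datum and integers $k\ge2$ and $N\ge1$, let $X^+=X^k\times\mathbb{CP}^N$. Let $\pi_1,\dots,\pi_k:X^+\to X$ be the projections, and let $L$ be the pullback of the tautological line bundle. Put
$$V^+=\bigoplus_{j=1}^k\pi_j^*V\otimes L^{\otimes j},\qquad\kappa^+=\bigoplus_j\pi_j^*\kappa\otimes1,\qquad G^+=\sum_jG\circ\pi_j.$$

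**Lemma 6.2.** *Let $(X,V,\kappa,G)$ be obstructed. Suppose that $G^+\le R$ for some $R\in\mathbb N$, and that $N\ge R\,(\operatorname{rank}V^+)^2$. Then $(X^+,V^+,\kappa^+,G^+)$ is obstructed.*

*Proof.* Let $p:Z\to X^+$, $H$, $x$ and $\sigma=(\sigma_1,\dots,\sigma_k)$ satisfy (6.1) for the new datum. Then $\operatorname{rank}x\le R$. We may assume $H\ne0$, by adding a trivial summand on which $x$ vanishes. Apply Lemma 5.1 to the $k$ summands of $p^*V^+$, and put $p_j=\pi_jpq:Z'\to X$. Since $x_j\sigma_j=x\sigma_j$,
$$\sigma_j^*(x_j-\theta)\sigma_j>p_j^*\kappa\otimes1.\tag{6.2}$$

For $0<\varepsilon<\theta/2$, let $\psi$ be the function that is zero on $[0,\varepsilon]$, is the identity on $[2\varepsilon,\infty)$, and is linear in between. By compactness we can choose $\varepsilon$ so that (6.2) still holds with $\psi(x_j)$ in place of $x_j$. Counting eigenvalues with multiplicity, put
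$$n_j=\#\{\text{eigenvalues of }x_j\text{ in }[\varepsilon,\infty)\}+\Lambda\dim\ker(x_j-\theta).$$
These functions on $Z'$ are upper semicontinuous, and
$$\Phi(\psi(x_j))\le n_j,\qquad\sum_jn_j\le\Phi(x)<\sum_jG\circ p_j.$$
So the open sets $\{n_j<G\circ p_j\}$ cover $Z'$. Shrink them to a closed cover $Y_1,\dots,Y_k$.

Over $Y_j$, regard $\sigma_j$ as a map $p_j^*V\to H\otimes L^{\otimes(-j)}$. Together with $\psi(x_j)\otimes1$, it satisfies (6.1) for the original datum. Hence $p_j^*\omega_X$ vanishes on $Y_j$, and so lifts to $H^*(Z',Y_j)$. The product of these lifts lies in $H^*(Z',Z')=0$. Thus $\alpha=\prod_j\pi_j^*\omega_X$ satisfies $q^*p^*\alpha=0$.

By Lemma 5.1, $p^*(\Delta_0^R\alpha)=0$, where
$$\Delta_0=\prod_{i<j}\mathrm e\big(\pi_i^*V^*\otimes\pi_j^*V\otimes L^{\otimes(j-i)}\big).$$
The class $\alpha$ annihilates all classes of positive degree that come from $X^k$. With $r=\operatorname{rank}V$ and $u=c_1(L)$, this gives
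$$\Delta_0^R\alpha=\prod_{i<j}\big((j-i)u\big)^{r^2R}\,\alpha.$$
This is a nonzero multiple of $u^M\alpha$, where $M=\binom k2r^2R\le N$. Hence $p^*(u^N\alpha)=0$. The class $u^N\alpha$ generates the top cohomology of $X^+$. ∎

## 7. Proof of Theorem C

### The algebra

Put $k_n=2^n$, $d_1=1$, $d_{n+1}=(k_n+1)d_n$ and $N_n=d_{n+1}^4$. Define
$$X_1=S^2,\qquad X_{n+1}=X_n^{k_n}\times\mathbb{CP}^{N_n}.$$
For $m\ge n$, let $J_{n,m}$ be the set of the $k_n\cdots k_{m-1}$ iterated coordinate projections $X_m\to X_n$. These are surjective. So we can choose points $\xi_m\in X_m$ such that $\{\pi(\xi_m):m\ge n,\ \pi\in J_{n,m}\}$ is dense in $X_n$ for every $n$.

Let $E_1$ be the trivial line bundle over $X_1$. Let $L_n$ be the pullback to $X_{n+1}$ of the tautological bundle on $\mathbb{CP}^{N_n}$, and put
$$E_{n+1}=\bigoplus_{j=1}^{k_n}\big(\pi_j^*E_n\otimes L_n^{\otimes j}\big)\ \oplus\ \big(X_{n+1}\times(E_n)_{\xi_n}\big).$$
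Then $\operatorname{rank}E_n=d_n$. Let $A_n$ be the algebra of sections of $\mathrm{End}(E_n)$. Embed $A_n$ unitally in $A_{n+1}$ by
$$b\mapsto\bigoplus_j(\pi_j^*b\otimes1)\oplus b(\xi_n),$$
and let $A$ be the inductive limit.

A nonzero $b\in A_n$ is nonzero at $\xi_m$ for some $m\ge n$. It then vanishes nowhere on $X_{m+1}$, so it is full in $A_{m+1}$. Hence $A$ is simple.

For $m\ge n$, the bundle $E_m$ has orthogonal summands $\pi^*E_n\otimes L_\pi$, for $\pi\in J_{n,m}$, where each $L_\pi$ is a line bundle. An element $b\in A_n$ acts on them by $\pi^*b\otimes1$, and on their complement by point evaluations. Write $\mathrm{Tr}$ for the unnormalized fibre trace. For $z\in X_m$,
$$\mathrm{Tr}\,b(z)=\sum_{\pi\in J_{n,m}}\mathrm{Tr}\,b(\pi z)+c_{n,m}(b).\tag{7.1}$$
Here $c_{n,m}(b)$ is a sum of $d_m/d_n-|J_{n,m}|$ values of $\mathrm{Tr}\,b$ at points of $X_n$ that do not depend on $z$. Moreover
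$$1\ge\frac{|J_{n,m}|\,d_n}{d_m}\ge\rho_n:=\prod_{i\ge n}\frac{k_i}{k_i+1}>0,\qquad\rho_n\to1.\tag{7.2}$$

Take a real function $b\in A_1$ with $b(\zeta_0)=0$ and $b(\zeta_1)=1$ for some points $\zeta_0,\zeta_1$. For $i=0,1$, choose a point of $X_m$ all of whose projections to $X_1$ equal $\zeta_i$. The normalized traces at these two points differ on $b$ by at least $\rho_1$. Taking limits along an ultrafilter shows that $A$ has at least two tracial states.

We use three standard facts about traces on such limits.

- **(T1)** On $A_n$, every $\tau\in T(A)$ is an average of normalized fibre traces.
- **(T2)** Suppose that a self-adjoint matrix $b$ over $A_n$ has $\tau(b)<0$ for all $\tau\in T(A)$. Then $\mathrm{Tr}\,b<0$ on $X_m$ for all large $m$. Otherwise a limit of normalized fibre traces would violate the hypothesis.
- **(T3)** The functions $\tau\mapsto\tau(h)$, for self-adjoint $h\in\bigcup_nA_n$, are dense in $\mathrm{Aff}(T(A))$.

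### Continuous ranks are constant

Suppose that $a\in(A\otimes\mathcal K)_+$ has a finite continuous rank function $f(\tau)=d_\tau(a)$, with minimum $\alpha$ and maximum $\beta>\alpha$. Put $\gamma=(\beta-\alpha)/4$, and fix an integer $C\ge\beta+3\gamma+1$. Choose $\tau_0\in T(A)$ and $t>0$ with
$$d_{\tau_0}((a-3t)_+)>\beta-\gamma.$$
By (T2), (T3) and (7.2), we can fix $n$ so large that the following hold.

1. There is $a_n\in M_l(A_n)_+$, for some $l$, with $\|a-a_n\|<t/2$.
2. There is a self-adjoint $h\in A_n$ with $f(\tau)<\tau(h)<f(\tau)+\gamma$ for all $\tau\in T(A)$, and with $\mathrm{Tr}\,h\le(\beta+\gamma)d_n$ on $X_n$.
3. We have $(1-\rho_n)(\beta+\gamma)\le\gamma\rho_n$ and $d_n\ge C^3$.

Put $\Lambda=Cd_n$ and $\varepsilon=\gamma\rho_n/\Lambda$. As $\theta\downarrow0$, the lower semicontinuous functions $\tau\mapsto d_\tau((a-2\theta)_+)$ increase to the continuous function $f$. By Dini's theorem we can fix $\theta\in(0,t)$ with
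$$d_\tau((a-2\theta)_+)>f(\tau)-\varepsilon\qquad(\tau\in T(A)).\tag{7.3}$$
We use Section 6 with these values of $\theta$ and $\Lambda$.

*Step 1: obstructed data.* By (P1), $(a-3t)_+\precsim(a_n-2t)_+$. By (T1), there is $\xi\in X_n$ at which $a_n$ has at least $D=\lceil(\beta-\gamma)d_n\rceil$ eigenvalues above $2t$. Note that $1\le D\le Cd_n$.

Let $V_n$ be the trivial bundle of rank $D$ over $X_n$. Extend $D$ corresponding orthonormal eigenvectors to sections of $E_n^{\oplus l}$. This gives a bundle map $\sigma_n:V_n\to E_n^{\oplus l}$. For a sufficiently small $\delta>0$, the section
$$\kappa_n=\sigma_n^*(a_n-2t)\sigma_n-\delta$$
is positive definite at $\xi$.

Put $G_n=\mathrm{Tr}\,h+2\gamma d_n$, so that $G_n\le Cd_n=\Lambda$. Applying (T1) to a trace that minimizes $f$ gives a point $\xi'\in X_n$ with
$$G_n(\xi')<(\alpha+3\gamma)d_n=(\beta-\gamma)d_n\le D.$$
By Lemma 6.1, $(X_n,V_n,\kappa_n,G_n)$ is obstructed.

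Iterate the construction of Section 6 with parameters $k_i$ and $N_i$, for $i\ge n$. This yields data $(X_m,V_m,\kappa_m,G_m)$ with
$$V_m=\bigoplus_{\pi\in J_{n,m}}\pi^*V_n\otimes L_\pi,\qquad\kappa_m=\bigoplus_\pi\pi^*\kappa_n\otimes1,\qquad G_m=\sum_\pi G_n\circ\pi.$$
Both $\operatorname{rank}V_m$ and $\max G_m$ are at most $Cd_m$. For $m>n$ we have $N_{m-1}=d_m^4\ge(Cd_m)^3$. By Lemma 6.2 and induction, all these data are obstructed.

*Step 2: a solution of (6.1) over all of $X_m$.* Let $\chi:[0,\infty)\to[0,1]$ be continuous, supported in $(0,2\theta)$, with $\chi(\theta)=1$. By (7.3), $d_\tau(\chi(a))<\varepsilon$ for all $\tau$.

Choose $\eta>0$ and $b\in M_{l'}(A_{n'})_+$, with $l'\ge l$ and $n'\ge n$, such that $\|a-b\|<\eta$. Put $x=(b-2\eta)_+$. By taking $\eta$ small, we ensure that
$$\|x-a\|<t/2,\qquad\|\chi(x)-\chi(a)\|<1/2.$$
Consider the positive contractions
$$b_1=\min\big(\eta^{-1}(b-\eta)_+,1\big),\qquad b_2=2\big(\chi(x)-\tfrac12\big)_+.$$
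By (P1), $b_1\precsim a$ and $b_2\precsim\chi(a)$. Hence $\tau(b_1)<\tau(h)$ and $\tau(b_2)<\varepsilon$ for all $\tau\in T(A)$.

In each fibre, $b_1$ is the identity on the range of $x$, and $b_2$ is the identity on $\ker(x-\theta)$. By (T2), there is $m\ge n'$ such that, everywhere on $X_m$,
$$\operatorname{rank}x<\mathrm{Tr}\,h,\qquad\Lambda\dim\ker(x-\theta)<\Lambda\varepsilon d_m=\gamma\rho_nd_m.$$
Using (7.1), (7.2) and conditions 2 and 3, we obtain for every $z\in X_m$
$$\begin{aligned}
\Phi(x(z))&<\sum_\pi\mathrm{Tr}\,h(\pi z)+(1-\rho_n)(\beta+\gamma)d_m+\gamma\rho_nd_m\\
&\le\sum_\pi\mathrm{Tr}\,h(\pi z)+2\gamma|J_{n,m}|d_n=G_m(z).
\end{aligned}$$

Let $H=E_m^{\oplus l'}$, and let $\sigma=\bigoplus_\pi\pi^*\sigma_n\otimes1:V_m\to H$. Since $\|x-a_n\|<t$ and $\theta<t$, we have $x-\theta\ge a_n-2t$. Therefore
$$\sigma^*(x-\theta)\sigma\ge\sigma^*(a_n-2t)\sigma=\kappa_m+\delta>\kappa_m.$$

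Thus (6.1) holds with $Z=X_m$ and $p=\mathrm{id}$. Step 1 gives $\omega_{X_m}=0$, a contradiction. Hence $f$ is constant. ∎
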